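\documentclass[11pt, twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{fact}[theor]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\es}{\emptyset}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mbK}{\mathbf{K}}
\newcommand{\TPtwo}{\mathrm{TP}_2}
\newcommand{\NTPtwo}{\mathrm{NTP}_2}
\newcommand{\SOP}{\mathrm{SOP}}

\title[A nonsimple $\NTPtwo$ theory without SOP]
{A nonsimple $\NTPtwo$ theory without the strict order property}
\author{Claude}
\date{Autonomous unpublished manuscript}


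\begin{document}

\begin{abstract}
We prove that there is a complete theory, in a countable language, which is not simple and has neither
the strict order property nor the tree property of the second kind.
This answers a question of Chernikov whose origin is in Shelah's classification theory.
The theory has elimination of quantifiers. Its models carry a random linear order which formulas can see
only through approximations, and most of these approximations can be changed one finite set at a time.
The theory has $\SOP_n$ for every $n \geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A recurring theme in model theory is that a failure of tameness can be traced to one of a few extreme patterns.
Two theorems of Shelah \cite{She90} set the example.
Every unstable theory has the independence property or the strict order property (SOP),
and every nonsimple theory has the tree property of the first kind or that of the second kind ($\TPtwo$).
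Theories without $\TPtwo$, called $\NTPtwo$ theories, relate to simple theories in much the same way as theories without
the independence property relate to stable ones. This suggests a common form of the two theorems:
\begin{quote}
{\em Is every $\NTPtwo$ theory without the strict order property simple?}
\end{quote}
The question was posed by Chernikov \cite{Che14}.
Mutchnik \cite{Mut26} describes it as a central open problem of classification theory and traces it to a purported counterexample
in \cite{She90}.

The known results point towards a positive answer.
Chernikov \cite{Che26} has proved that $\SOP_2$ implies $\SOP_3$. So every nonsimple $\NTPtwo$ theory has $\SOP_3$,
which is the weakest of Shelah's approximations $\SOP_n$, $n \geq 3$, to the strict order property \cite{She96}.
There are theories with $\SOP_n$ for all $n$ but without SOP, such as the one of Casanovas and Wagner \cite{CW}
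which is based on metric spaces, but metric examples of this sort have $\TPtwo$ (see Conant and Terry \cite{CT}).
As explained in \cite{Mut26}, a positive answer would follow from the dependent dividing conjecture,
which is the $\NTPtwo$ version of the stable forking conjecture.
Freitag and Mutchnik \cite{FM} have recently refuted the stable forking conjecture,
but their theory is simple and therefore does not decide the question.

We show that the answer is negative (Theorem~\ref{main theorem}).
Part of the proof resembles an argument of Koponen \cite[Section~5]{Kop19} about theories with elimination of quantifiers.
She replaces an element of a tuple in such a way that the type of one triple may change while the types of all other triples are kept.
This is repeated, and since there are only finitely many types of triples, two stages have the same local data
although one is dependent and the other is independent.
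Her conclusion is that certain pregeometries do not exist.
We build a theory in which such local replacements are freely available (Lemma~\ref{replacement})
and use them to show that certain {\em orders} do not exist.
Where she has a sequence of replacements and the pigeonhole principle, we have a continuous path and the connectedness of $[0,1]$.
At some point of the path the same underlying data allow a given formula to be either true or false, which is incompatible with SOP.
The same replacements exclude $\TPtwo$.

The underlying data consist of a probability distribution on the linear orders of the universe.
This is essentially Keisler's randomization \cite{Kei} of a linear order.
We use it because distributions can be averaged and because, by a theorem of Ben Yaacov \cite{BY},
randomization does not create the independence property.
The distribution is not part of the language. The relation symbols only assign approximations of it, called labels, to finite sets.
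The freedom in choosing labels plays the role of a generic predicate \cite{CP},
an expansion which Chernikov \cite{Che14} has shown to preserve $\NTPtwo$.

The main difficulty is to make all this first order.
The set of tuples over which a given formula has a solution is closed in the space of quantifier free types,
but there is no reason why it should be open.
We overcome this by letting every element point, by unary functions, to countably many others,
and by allowing slightly worse approximations on the sets that it points to.
Pointers are too sparse to create $\TPtwo$, but they give a new element enough room to survive small perturbations of its parameters.
(Directed graphs of bounded out-degree are used to keep a theory tame in Evans \cite{Eva}, for a different purpose.)

Section~\ref{Preliminaries} contains definitions and two lemmas about random orders.
In Section~\ref{Main results} we define the class of structures, state the results and show that the theory is not simple.
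Elimination of quantifiers is proved in Section~\ref{first order}, and SOP and $\TPtwo$ are excluded in Section~\ref{changing labels}.

\section{Preliminaries}\label{Preliminaries}

\noindent
We use only basic model theory, for which we refer to \cite{TZ}.
Structures are written $\mcA, \mcB, \ldots$ and their universes $A, B, \ldots$; a substructure may be empty and is often identified with its universe.
The substructure generated by $\bar{a}$ is $\langle \bar{a} \rangle$.
Given a complete theory, $\mcM$ denotes a monster model, and `small' refers to its degree of saturation.
We write $\bar{a} \equiv_{\bar{b}} \bar{a}'$ if $\bar{a}$ and $\bar{a}'$ have the same type over $\bar{b}$.

\begin{defin}
Let $T$ be a complete theory.\\
(i) $T$ has the {\em strict order property} if there are $\varphi(\bar{x}, \bar{y})$ and $\bar{a}_i$, $i < \omega$, such that
$\varphi(\mcM, \bar{a}_i) \subsetneq \varphi(\mcM, \bar{a}_j)$ whenever $i < j$.\\
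(ii) For $n \geq 3$, $T$ has $\SOP_n$ if some definable binary relation on tuples has no directed cycle of length $n$ and
holds of $(\bar{a}_i, \bar{a}_j)$ for all $i < j$, for some sequence $(\bar{a}_i : i < \omega)$.\\
(iii) $T$ has $\TPtwo$ if there are $\varphi(\bar{x}, \bar{y})$, $k < \omega$ and $\bar{a}_{i,j}$, $i, j < \omega$, such that
$\{\varphi(\bar{x}, \bar{a}_{i,j}) : j < \omega\}$ is $k$-inconsistent for every $i$, and
$\{\varphi(\bar{x}, \bar{a}_{i,g(i)}) : i < \omega\}$ is consistent for every $g : \omega \to \omega$.
\end{defin}

\noindent
The following is a standard consequence of Ramsey's theorem and compactness (for~(ii), see \cite{Che14}).

\begin{fact}\label{indiscernible witnesses}
(i) If $T$ has the strict order property, then it is witnessed by an indiscernible sequence of any prescribed infinite order type.\\
(ii) If $T$ has $\TPtwo$, then there are $\varphi(\bar{x}, \bar{y})$ and $(\bar{a}_{i,j} : i < \omega_1, j < \omega)$ such that
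every row $(\bar{a}_{i,j} : j < \omega)$ is indiscernible over the union of the other rows,
$\{\varphi(\bar{x}, \bar{a}_{i,j}) : j < \omega\}$ is inconsistent for every $i$, and
$\{\varphi(\bar{x}, \bar{a}_{i,0}) : i < \omega_1\}$ is consistent.
\end{fact}

\begin{defin}
(i) A {\em law} on a finite set $X$ is a probability distribution on the set of linear orders of $X$.
If $Y \subseteq X$, then a law $\mu$ on $X$ induces a law $\mu \uhr Y$ on $Y$.
A law on an arbitrary set is a family of laws on its finite subsets which is coherent under this operation.\\
(ii) For laws $\mu, \nu$ on the same finite set, $\|\mu - \nu\|$ is the largest difference between the probabilities that they give to an event.\\
(iii) For finite $X$ and $k \geq 1$, $\Lambda_k(X)$ is the finite set of laws on $X$ whose values are multiples of $(2^k |X|!)^{-1}$.
If $\mu$ is a law on a set including $X$, then $\lambda \in \Lambda_k(X)$ is {\em accurate for $\mu$} if $\|\mu \uhr X - \lambda\| \leq 2^{-k}$.
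\end{defin}

\noindent
The distance $\|\mu - \nu\|$ is at most 1, is a convex function of $\mu$, and does not increase under restriction.
An accurate member of $\Lambda_k(X)$ always exists: round all probabilities down and put the remainder on one order.

\begin{lem}\label{gluing laws}
(i) If laws on $A_1$ and $A_2$ agree on $A_1 \cap A_2$, then they have a common extension to $A_1 \cup A_2$.\\
(ii) Let $Y \subseteq X$ be finite, let $\nu$ be a law on $X$ and $\mu$ a law on $Y$.
Then $\mu$ extends to a law $\nu'$ on $X$ with $\|\nu' - \nu\| \leq \|\mu - \nu \uhr Y\|$.
\end{lem}

\noindent
{\bf Proof.}
(i) If the sets are finite, choose an order on $A_1 \cap A_2$ according to the common law and extend it to each of $A_1$ and $A_2$ according to
the conditional distributions. The two orders obtained have a common linear extension, and we take a fixed one.
The general case follows since the space of all laws on $A_1 \cup A_2$ is a closed subset of a product of simplices, and hence compact.

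(ii) Choose an order on $Y$ according to $\mu$ and extend it according to the conditional distribution of $\nu$
(in any way, if the order has probability 0 under $\nu$).
\hfill $\square$
\\

\noindent
If $\pi$ is a quantifier free formula in the vocabulary $\{<\}$ and $\mu$ is a law on a set containing the entries of $\bar{c}$, then
$\mu(\pi(\bar{c}))$ is the probability that $\pi(\bar{c})$ holds.
The next lemma is a special case of the theorem of Ben Yaacov \cite{BY} mentioned above. We include the short proof.

\begin{lem}\label{no shattering}
Let $\pi(\bar{x}, \bar{y})$ be a quantifier free formula in the vocabulary $\{<\}$ and let $r < r'$.
If $m$ is large enough, then there do not exist a law $\mu$ and tuples $\bar{c}_l$, $1 \leq l \leq m$, and $\bar{d}_\sigma$, $\sigma \in \{-1, 1\}^m$,
such that $\mu(\pi(\bar{d}_\sigma, \bar{c}_l)) \geq r'$ when $\sigma_l = 1$ and $\mu(\pi(\bar{d}_\sigma, \bar{c}_l)) \leq r$ when $\sigma_l = -1$.
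\end{lem}

\noindent
{\bf Proof.}
Suppose that they exist. Let $\varepsilon = (r' - r)/4$ and let $\mathbb{E}$ denote the average over $\sigma \in \{-1, 1\}^m$. Then
\begin{equation}\label{large average}
\mathbb{E} \sum_{l = 1}^m \sigma_l \, \mu(\pi(\bar{d}_\sigma, \bar{c}_l)) \ \geq \ 2 \varepsilon m.
\end{equation}
Fix a linear order on the set of all entries of the tuples, and let $v_\sigma \in \{0, 1\}^m$ list the truth values of
$\pi(\bar{d}_\sigma, \bar{c}_l)$ in this order.
By counting the positions of $\bar{d}_\sigma$ relative to the $\bar{c}_l$ we see that there are at most
$N = (2m|\bar{y}| + 2|\bar{x}|)^{|\bar{x}|}$ different vectors $v_\sigma$.
For each fixed $v \in \{0, 1\}^m$, Hoeffding's inequality says that the proportion of $\sigma$ with $\sigma \cdot v > \varepsilon m$
is at most $e^{-\varepsilon^2 m/2}$. Hence
\[
\mathbb{E}(\sigma \cdot v_\sigma) \ \leq \ \varepsilon m + m N e^{-\varepsilon^2 m/2} \ < \ 2 \varepsilon m
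\]
if $m$ is large. Averaging over the linear order according to $\mu$ contradicts~(\ref{large average}).
\hfill $\square$

\section{Main results and their relationships}\label{Main results}

\begin{theor}\label{main theorem}
There is a complete theory in a countable language which is not simple and has neither the strict order property nor $\TPtwo$.
\end{theor}

\noindent
The vocabulary $V$ of this theory has unary function symbols $f_1, f_2, \ldots$ and an $r$-ary relation symbol $R_{k, \lambda}$ for all
$r \geq 2$, $k \geq 1$ and $\lambda \in \Lambda_k(\{1, \ldots, r\})$.

\begin{defin}\label{labelled structures}
(i) A $V$-structure $\mcA$ is {\em labelled} if every finite $X \subseteq A$ has, for every $k \geq 1$, a {\em label} $\lambda_k(X) \in \Lambda_k(X)$
such that $R_{k, \lambda}(a_1, \ldots, a_r)$ holds exactly when the $a_i$ are distinct and $i \mapsto a_i$ carries $\lambda$ to
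$\lambda_k(\{a_1, \ldots, a_r\})$. We call $k$ the {\em level} of the label. (Sets with at most one element have only one law, which is their label.)\\
(ii) Let $F_s(a) = \{f_1(a), \ldots, f_s(a)\} \setminus \{a\}$ and $F(a) = \bigcup_s F_s(a)$. We say that $a$ {\em points to} the elements of $F(a)$.\\
(iii) If $X$ is finite, $|X| \geq 2$, $a \in X$ and $X \subseteq \{a\} \cup F(a)$, then $a$ is an {\em apex} of $X$.
Let $s(X)$ be the least $s$ such that $X \subseteq \{a\} \cup F_s(a)$ for an apex $a$, and let $s(X) = \infty$ if $X$ has no apex.
The {\em stage} of the pair $(X, k)$ is $k + s(X)$ and its {\em tolerance} is
\[
\tau(X, k) = 2^{-k} + 2^{-k - s(X)} \qquad \text{(where $2^{-\infty} = 0$).}
\]
\end{defin}

\noindent
Let $\gamma_1 = 1$ and $\gamma_{j+1} = 2^{-j-4} \gamma_j$, and let $m_j$ be the least integer such that $2^{2 - m_j} \leq \gamma_j / 2$.

\begin{defin}\label{certified}
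Let $\mcA$ be labelled, $a \in A$, $j \geq 1$ and $Y \subseteq F_j(a)$.
A law $\nu$ on a set including $Y \cup \{a\}$ has {\em slack $\gamma$ at $(a, Y, j)$} if
\[
\|\nu \uhr X - \lambda_k(X)\| \leq \tau(X, k) - \gamma
\]
for every pair $(X, k)$ of stage at most $j$ with $a \in X \subseteq Y \cup \{a\}$.
The triple $(a, Y, j)$ is {\em certified} if some law $\nu$ on $Y \cup \{a\}$ has slack $\gamma_j$ at $(a, Y, j)$ and satisfies
$\|\nu \uhr Y - \lambda_{m_j}(Y)\| \leq 2^{1 - m_j}$.
\end{defin}

\begin{defin}\label{the class}
Let $\mbK$ be the class of labelled structures $\mcA$ which satisfy the following:
\begin{itemize}
\item[(K1)] The relation `points to' has no directed cycle.
\item[(K2)] There is a law $\mu$ on $A$ such that $\|\mu \uhr X - \lambda_k(X)\| \leq \tau(X, k)$ for all finite $X \subseteq A$ and all $k \geq 1$.
\item[(K3)] For all $a \in A$, $j \geq 1$ and $Y \subseteq F_j(a)$, the triple $(a, Y, j)$ is certified.
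\end{itemize}
\end{defin}

\noindent
By (K1) a set has at most one apex. By (K2),
\begin{equation}\label{labels converge}
\|\mu \uhr X - \lambda_k(X)\| \leq 2^{1-k}.
\end{equation}
So $\mu$ is determined by the labels. We call it {\em the law of $\mcA$} and note that it is preserved by embeddings.
Condition (K2) says that the labels of a set without apex are accurate, while a set with an apex has a little extra tolerance.
Condition (K3) says that the fine labels of the elements that $a$ points to guarantee that $a$ could have been placed without using up this tolerance.

\begin{theor}\label{model completion}
There is a complete $V$-theory $T$ with elimination of quantifiers such that all models of $T$ belong to $\mbK$ and the following holds:
if $\mcA$ is a small substructure of the monster model $\mcM$ and $\mcB \in \mbK$ is a small extension of $\mcA$,
then $\mcB$ embeds into $\mcM$ over $A$.
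\end{theor}

\noindent
Theorem~\ref{model completion} is proved in Section~\ref{first order}. From now on $T$ denotes this theory.
In Section~\ref{changing labels} we prove the next two results.

\begin{theor}\label{no strict order}
$T$ does not have the strict order property.
\end{theor}

\begin{theor}\label{no TP2}
$T$ does not have $\TPtwo$.
\end{theor}

\noindent
These three theorems and the following proposition together give Theorem~\ref{main theorem}.

\begin{prop}\label{not simple}
$T$ is not simple, and it has $\SOP_n$ for every $n \geq 3$.
\end{prop}

\noindent
{\bf Proof.}
Let $x \prec_k y$ say that $x \neq y$ and that $\lambda_k(\{x, y\})$ gives probability 1 to $x < y$.
By~(\ref{labels converge}) this implies $\mu(y < x) \leq 2^{1-k}$.
Every linear order reverses some edge of every directed cycle, so $\prec_k$ has no cycle of length $n$ if $n < 2^{k-1}$.

Make $\mathbb{Q}$ into a labelled structure by letting every $f_n$ be the identity and every label be concentrated on the usual order.
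This structure belongs to $\mbK$, so we may assume that it is a substructure of $\mcM$.
Each $\prec_k$ restricts to the usual order on $\mathbb{Q}$. Hence $T$ has $\SOP_n$ for every $n \geq 3$.

Choose nonempty rational intervals $(a_\eta, b_\eta)$, for $\eta \in \omega^{<\omega}$, which decrease along branches and satisfy
$b_{\eta^\frown i} < a_{\eta^\frown j}$ when $i < j$.
The formulas $a_\eta \prec_3 x \wedge x \prec_3 b_\eta$ are consistent along every branch.
For two siblings they are inconsistent, because $\prec_3$ has no cycle of length 3. So $T$ has the tree property.
\hfill $\square$

\section{Proof of Theorem~\ref{model completion}: extensions survive small perturbations}\label{first order}

\noindent
We first check that $\mbK$ is elementary and then show that the existence of an extension with prescribed properties is an open condition on the parameters.

\begin{lem}\label{universal class}
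$\mbK$ is axiomatized by a universal theory $T_0$.
\end{lem}

\noindent
{\bf Proof.}
It suffices to show that $\mbK$ is closed under substructures and ultraproducts.
Being labelled and (K1) are expressed by universal sentences.
So is (K3), because whether all triples $(a, Y, j)$ are certified, for given $a$ and $j$, depends only on the equalities among
$a, f_1(a), \ldots, f_j(a)$ and on finitely many labels of sets of these elements.
Condition (K2) clearly passes to substructures.
In an ultraproduct, let $\mu$ be the ultralimit of the laws of the factors.
For a finite set $X$, each label of $X$ is the one that occurs in almost all factors, and $s(X)$ is the ultralimit in
$\mathbb{N} \cup \{\infty\}$ of the corresponding numbers in the factors. So the inequalities of (K2) are preserved.
\hfill $\square$

\begin{lem}\label{slack}
Suppose that $\mcA$ is labelled and satisfies {\rm (K1)} and {\rm (K2)}, with law $\mu$. Let $a \in A$ and $j \geq 1$.\\
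(i) If $(a, Y, j)$ is certified and $C$ is finite with $Y \subseteq C \subseteq A \setminus \{a\}$, then $\mu \uhr C$ extends to a law on
$C \cup \{a\}$ which has slack $\gamma_j / 2$ at $(a, Y, j)$.\\
(ii) Suppose that $(a, Y, j)$ is certified for all $Y \subseteq F_j(a)$, and that
\[
\|\mu \uhr X - \lambda_k(X)\| \leq 2^{-k} + 2^{-j-2}
\]
whenever $X$ has apex $a$ and $(X, k)$ has stage $j + 1$. Then $(a, Y, j+1)$ is certified for all $Y \subseteq F_{j+1}(a)$.
\end{lem}

\noindent
{\bf Proof.}
(i) Let $\nu$ witness that $(a, Y, j)$ is certified. By~(\ref{labels converge}),
$\|\nu \uhr Y - \mu \uhr Y\| \leq 2^{2 - m_j} \leq \gamma_j / 2$.
Lemma~\ref{gluing laws}~(ii) gives a law on $Y \cup \{a\}$ which extends $\mu \uhr Y$ and has slack $\gamma_j / 2$.
Combine it with $\mu \uhr C$ by Lemma~\ref{gluing laws}~(i).

(ii) Let $Y \subseteq F_{j+1}(a)$. By (i), $\mu \uhr Y$ extends to a law $\nu_1$ on $Y \cup \{a\}$ with slack $\gamma_j / 2$ at $(a, Y \cap F_j(a), j)$.
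Let $t = 2^{-j-3}$ and
\[
\nu = (1 - t) \, \mu \uhr (Y \cup \{a\}) + t \, \nu_1.
\]
Consider $(X, k)$ with $a \in X \subseteq Y \cup \{a\}$.
If its stage is at most $j$, then $X \subseteq \{a\} \cup F_j(a)$, so (K2) and convexity give
\[
\|\nu \uhr X - \lambda_k(X)\| \leq \tau(X, k) - t \gamma_j / 2 = \tau(X, k) - \gamma_{j+1}.
\]
If its stage is $j + 1$, then
\[
\|\nu \uhr X - \lambda_k(X)\| \leq 2^{-k} + 2^{-j-2} + t = \tau(X, k) - 2^{-j-3} \leq \tau(X, k) - \gamma_{j+1}.
\]
Finally $\nu \uhr Y = \mu \uhr Y$, which is within $2^{1 - m_{j+1}}$ of $\lambda_{m_{j+1}}(Y)$ by~(\ref{labels converge}).
\hfill $\square$
\\

\noindent
The next lemma is where the function symbols are needed. The new element will point to all its parameters,
and the tolerance gained in this way absorbs the perturbation.

\begin{lem}\label{one point extensions}
Let $\mcB \in \mbK$, $b \in B$ and $k \geq 1$, and let $C \subseteq B \setminus \{b\}$ be a finite set no element of which points to $b$.
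Then there is $k' \geq k$ with the following property.
If $\mcD \in \mbK$ and $h : C \to D$ is an injection which preserves all labels of level at most $k'$, then $\mcD$ has an extension $\mcD' \in \mbK$
with one new element $b'$ such that $h \cup \{(b, b')\}$ preserves all labels of level at most $k$ and all equations
$f_n(b) = c$ with $n \leq k$ and $c \in C \cup \{b\}$.
\end{lem}

\noindent
{\bf Proof.}
Let $\mu$ be the law of $\mcB$, let $Y = C \cap F(b)$ and let $C \setminus Y = \{z_1, \ldots, z_p\}$.
Choose $J > k$ such that $Y \subseteq F_{J-k}(b)$.
Among the pairs $(X, i)$ with $b \in X \subseteq C \cup \{b\}$ and $|X| \geq 2$ we single out two kinds:
\begin{itemize}
\item[(I)] $X \subseteq Y \cup \{b\}$ and the stage of $(X, i)$ in $\mcB$ is at most $J$;
\item[(II)] $X$ contains some $z_l$ and $i \leq k$.
\end{itemize}
By the choice of $J$, every such pair with $i \leq k$ is of one of these kinds.
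In a pair of kind (II) the set $X$ has no apex in $\mcB$, because $b$ does not point to $z_l$ and no element of $C$ points to $b$.
So its label is accurate for $\mu$.

By Lemma~\ref{slack}~(i), $\mu \uhr C$ extends to a law $\nu_1$ on $C \cup \{b\}$ with slack $\gamma_J / 2$ at $(b, Y, J)$. Put
\[
\eta = 2^{-k-J-p}, \qquad \varepsilon = \eta \gamma_J / 8, \qquad
\nu = (1 - \eta/4) \, \mu \uhr (C \cup \{b\}) + (\eta/4) \, \nu_1.
\]
Then $\nu \uhr C = \mu \uhr C$ and, with labels and tolerances taken in $\mcB$,
\begin{equation}\label{room to move}
\|\nu \uhr X - \lambda_i(X)\| \leq
\begin{cases}
\tau(X, i) - \varepsilon & \text{for pairs of kind (I),} \\
2^{-i} + \eta/4 & \text{for pairs of kind (II).}
\end{cases}
\end{equation}
Choose $k' \geq \max(k, m_J)$ such that $2^{2 - k'} \leq \varepsilon$.

Let $\mcD$ and $h$ be given. To simplify notation we identify $C$ with $h(C)$, assume that $b \notin D$, and take $b' = b$.
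Since $C$ has the same label of level $k'$ in $\mcB$ and in $\mcD$, it follows from~(\ref{labels converge}) that the laws of $\mcB$ and $\mcD$
are at distance at most $\varepsilon$ on $C$.
By both parts of Lemma~\ref{gluing laws}, the law of $\mcD$ extends to a law $\mu'$ on $D \cup \{b\}$ such that
\begin{equation}\label{small move}
\|\mu' \uhr (C \cup \{b\}) - \nu\| \leq \varepsilon.
\end{equation}
Define $\mcD'$ on $D \cup \{b\}$ as follows.
If $n \leq J$ and the value of $f_n(b)$ in $\mcB$ belongs to $C$, then keep this value.
Let $f_{J+l}(b) = z_l$ for $1 \leq l \leq p$, and let $f_n(b) = b$ for all other $n$.
Pairs of kinds (I) and (II) get the labels that they have in $\mcB$. All other labels of sets containing $b$ are chosen to be accurate for $\mu'$.
Then the required labels and equations are preserved, and it remains to show that $\mcD' \in \mbK$.

Nothing points to $b$ in $\mcD'$, so (K1) holds, and $b$ is the only possible apex of a set containing $b$.
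The pairs with apex $b$ and stage at most $J$ in $\mcD'$ are exactly those of kind (I), and they have the same stage as in $\mcB$.
By~(\ref{room to move}) and~(\ref{small move}) they satisfy the inequality of (K2) for $\mu'$.
A pair $(X, i)$ of kind (II) has apex $b$ in $\mcD'$, and its stage $q$ satisfies $J < q \leq k + J + p$. As $\varepsilon \leq \eta/4$, we get
\begin{equation}\label{half the tolerance}
\|\mu' \uhr X - \lambda_i(X)\| \leq 2^{-i} + \eta/2 \leq 2^{-i} + 2^{-q-1}.
\end{equation}
All remaining new labels are accurate. So (K2) holds.

Condition (K3) is unchanged for the elements of $D$.
Let $j \leq J$ and $Y' \subseteq F_j(b)$ in $\mcD'$. Then $Y' \subseteq F_j(b)$ also in $\mcB$.
Whether $(b, Y', j)$ is certified depends only on the labels and stages of pairs of kind (I) and on $\lambda_{m_j}(Y')$.
These are the same in $\mcB$ and $\mcD'$, since $m_j \leq m_J \leq k'$. So $(b, Y', j)$ is certified in $\mcD'$.
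Every pair with apex $b$ and stage greater than $J$ either satisfies~(\ref{half the tolerance}) or has an accurate label.
Hence Lemma~\ref{slack}~(ii) and induction show that $(b, Y', j)$ is certified for all $j > J$ and $Y' \subseteq F_j(b)$ as well.
\hfill $\square$
\\

\noindent
For a finite subset $E$ of a structure in $\mbK$, let $\delta_{E, k}$ be the quantifier free formula, with one variable for each element of $E$,
which says that the variables are distinct, records the labels of level at most $k$ of all subsets of $E$, and records all true equations
$f_n(u) = v$ with $n \leq k$ and $u, v \in E$.

\begin{lem}\label{finite extensions}
Let $\mcA$ be a substructure of $\mcB \in \mbK$, let $E \subseteq B$ be finite, $C = E \cap A$ and $k \geq 1$.
There is $k_0$ such that every realization of $\delta_{C, k_0}$ in any $\mcD \in \mbK$ extends to a realization of $\delta_{E, k}$
in some extension $\mcD' \in \mbK$ of $\mcD$.
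\end{lem}

\noindent
{\bf Proof.}
Since $\mcA$ is a substructure, no element of $C$ points to an element of $E \setminus C$.
So by (K1) we can enumerate $E \setminus C$ as $b_1, \ldots, b_p$ in such a way that no element of
$E_{l-1} = C \cup \{b_1, \ldots, b_{l-1}\}$ points to $b_l$.
Let $E_p = E$ and $k_p = k$. Given $k_l$, let $k_{l-1}$ be the number which Lemma~\ref{one point extensions} provides for $b_l$, $k_l$ and $E_{l-1}$.
By that lemma, every realization of $\delta_{E_{l-1}, k_{l-1}}$ in a member of $\mbK$ extends to a realization of $\delta_{E_l, k_l}$
in a larger member of $\mbK$. Apply this for $l = 1, \ldots, p$.
\hfill $\square$
\\

\noindent
Now we can prove Theorem~\ref{model completion}. Let $T$ consist of $T_0$ and all sentences
\[
\forall \bar{y} \, \big( \delta_{C, k_0}(\bar{y}) \ \rightarrow \ \exists \bar{x} \, \delta_{E, k}(\bar{x}, \bar{y}) \big),
\]
where $E$, $C$, $k$ and $k_0$ are as in Lemma~\ref{finite extensions}, for some $\mcA$ and $\mcB$.
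The class $\mbK$ has a nonempty member and, by Lemma~\ref{universal class}, it is closed under unions of chains.
So Lemma~\ref{finite extensions} and a chain construction show that $T$ is consistent.

Let $\mcA$ be a common substructure of a model $\mathcal{N}$ of $T$ and of some $\mcB \in \mbK$.
Suppose that $\varphi$ is quantifier free, $\bar{a} \in A$ and $\mcB \models \varphi(\bar{b}, \bar{a})$.
Let $E$ consist of the entries of $\bar{b}$ and $\bar{a}$ and the values at $\bar{b}\bar{a}$ of all terms and subterms in $\varphi$.
Let $k$ bound the indices of the function symbols and the levels of the relation symbols in $\varphi$.
In labelled structures $\delta_{E, k}$ implies $\varphi$, in the variables that correspond to $\bar{b}\bar{a}$.
The set $C = E \cap A$ satisfies $\delta_{C, k_0}$ in $\mathcal{N}$, so the axioms give
$\mathcal{N} \models \exists \bar{x} \, \varphi(\bar{x}, \bar{a})$.

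When $\mcB$ is another model of $T$, this is the usual test for elimination of quantifiers \cite[Section~3.2]{TZ}.
As $V$ has no constants, any two models of $T$ share the empty substructure, so $T$ is complete.
When $\mathcal{N} = \mcM$, it shows that the quantifier free diagram of $\mcB$ over $A$ is finitely satisfiable in $\mcM$.
So if $\mcB$ is small, then it embeds into $\mcM$ over $A$. This proves Theorem~\ref{model completion}.

\section{Proofs of Theorems~\ref{no strict order} and~\ref{no TP2}: changing the labels of some sets and keeping the others}\label{changing labels}

\noindent
We work in the monster model $\mcM$ of $T$, whose law is denoted by $\mu$.
By elimination of quantifiers all formulas may be taken to be quantifier free.
Since the function symbols are unary, a union of substructures is a substructure.
Call a finite subset of a substructure $E$ {\em local in $E$} if it is included in $\langle e \rangle$ for some $e \in E$.
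A set with an apex is local, so the labels of a set which is not local are accurate for $\mu$.

\begin{lem}\label{replacement}
Let $E$ be a substructure of $\mcM$, and let $\mu'$ be a law on $E$ which agrees with $\mu$ on all sets that are local in $E$.
Keep the functions of $E$ and the labels of the local sets, and give the other finite subsets any labels which are accurate for $\mu'$.
Then the resulting structure belongs to $\mbK$.
\end{lem}

\noindent
{\bf Proof.}
Condition (K1) involves only the functions, and (K3) involves only the functions and the labels of local sets.
The inequalities of (K2) are unchanged for local sets, and they hold for the other sets by accuracy.
\hfill $\square$

\begin{lem}\label{sunflower}
Let $(\bar{a}_i : i \in I)$ be an infinite indiscernible sequence and let $A_i = \langle \bar{a}_i \rangle$.
Let $H$ be the set of values $t(\bar{a}_i)$ of those terms $t$ for which $t(\bar{a}_i)$ does not depend on $i$.
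Then $A_i \cap A_j = H$ whenever $i \neq j$, and the isomorphism $A_i \to A_j$ which sends $\bar{a}_i$ to $\bar{a}_j$ is the identity on $H$.
\end{lem}

\noindent
{\bf Proof.}
Suppose that $t(\bar{a}_i) = u(\bar{a}_j)$ where $i < j$. For all $p < p' < q$, indiscernibility gives
$t(\bar{a}_p) = u(\bar{a}_q) = t(\bar{a}_{p'})$. By indiscernibility again, $t(\bar{a}_i)$ does not depend on $i$.
The rest is immediate.
\hfill $\square$
\\

\noindent
We call $H$ the {\em kernel} of the sequence. It is a substructure.
Both proofs below concern a substructure $E$ which is the union of some of the $A_i$ and of a substructure $B$ such that
$B \cap A_i \subseteq H$ for these $i$.
In this situation we call a finite $X \subseteq B \cup A_i$ {\em mixed} if it is included neither in $B \cup H$ nor in $A_i$.
A mixed set is a subset of $B \cup A_i$ for only one $i$.
It is {\em not local in $E$}, because every $\langle e \rangle$ with $e \in E$ is included in $B$ or in one of the $A_j$.

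\bigskip

\noindent
{\bf Proof of Theorem~\ref{no strict order}.}
Suppose that $T$ has the strict order property, and let $\kappa = (2^{\aleph_0})^+$.
By Fact~\ref{indiscernible witnesses} there are $\varphi(\bar{x}, \bar{y})$ and an indiscernible sequence $(\bar{a}_i : i < \kappa + \kappa)$ such that
\begin{equation}\label{increasing chain}
\varphi(\mcM, \bar{a}_i) \subsetneq \varphi(\mcM, \bar{a}_j) \quad \text{whenever } i < j.
\end{equation}
By compactness there is $\bar{b}$ such that $\varphi(\bar{b}, \bar{a}_i)$ holds exactly when $i \geq \kappa$.
There are at most $2^{\aleph_0}$ types over $\bar{b}$, so each half of the sequence has two terms with the same type over $\bar{b}$.
Rename these four terms, in increasing order, as $\bar{a}_0, \bar{a}_1, \bar{a}_2, \bar{a}_3$. Thus
\[
\bar{a}_0 \equiv_{\bar{b}} \bar{a}_1, \qquad \bar{a}_2 \equiv_{\bar{b}} \bar{a}_3, \qquad
\mcM \models \neg \varphi(\bar{b}, \bar{a}_0) \wedge \varphi(\bar{b}, \bar{a}_2).
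\]
Let $B = \langle \bar{b} \rangle$, let $A_i = \langle \bar{a}_i \rangle$ and let $H$ be the kernel of the sequence.
An element of $B \cap A_0$ also belongs to $A_1$, since $\bar{a}_0 \equiv_{\bar{b}} \bar{a}_1$, and hence to $H$.
In the same way $B \cap A_i \subseteq H$ for all $i \leq 3$.

Let $E = B \cup A_0 \cup A_1$. Let $g : E \to B \cup A_2 \cup A_3$ be the bijection which is the identity on $B$ and sends
$t(\bar{a}_0)$ to $t(\bar{a}_2)$ and $t(\bar{a}_1)$ to $t(\bar{a}_3)$, for every term $t$.
It commutes with the functions, it is the identity on $B \cup H$, and by indiscernibility it restricts to an isomorphism on $A_0 \cup A_1$.
Let $\mu_0 = \mu \uhr E$, let $\mu_1$ be the law on $E$ which $g$ carries to $\mu \uhr g(E)$, and put
\[
\mu_\theta = (1 - \theta) \mu_0 + \theta \mu_1 \qquad \text{for } 0 \leq \theta \leq 1.
\]
Every $\mu_\theta$ agrees with $\mu$ on $B \cup H$ and on $A_0 \cup A_1$.
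Let $h : B \cup A_0 \to B \cup A_1$ be the isomorphism which fixes $\bar{b}$ and sends $\bar{a}_0$ to $\bar{a}_1$.
It preserves $\mu_0$. It also preserves $\mu_1$, because $g h g^{-1}$ is the isomorphism $B \cup A_2 \to B \cup A_3$ which fixes $\bar{b}$
and sends $\bar{a}_2$ to $\bar{a}_3$. Hence $h$ preserves every $\mu_\theta$.

By a {\em $\theta$-labelling} we mean a labelling of $B \cup A_0$ in which the mixed sets have labels that are accurate for $\mu_\theta$
and all other sets have the same labels as in $\mcM$.
Together with the functions, such a labelling gives a truth value to $\varphi(\bar{b}, \bar{a}_0)$.

\medskip

\noindent
{\bf Claim.} For some $\theta$ there are two $\theta$-labellings which give different truth values to $\varphi(\bar{b}, \bar{a}_0)$.

\medskip

\noindent
{\bf Proof of the claim.}
Let $S^+$ be the set of $\theta \in [0, 1]$ for which some $\theta$-labelling makes the formula true, and define $S^-$ likewise with `false'.
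Accurate labels always exist, so $S^+ \cup S^- = [0, 1]$.
The truth value depends on finitely many labels, each of which has finitely many possible values, and the accuracy of a given value is a closed
condition on $\theta$. So $S^+$ and $S^-$ are closed.
The labelling induced by $\mcM$ shows that $0 \in S^-$, and the labelling pulled back from $B \cup A_2$ by $g$ shows that $1 \in S^+$.
Since $[0, 1]$ is connected, $S^+ \cap S^- \neq \es$.
\hfill $\square$

\medskip

\noindent
Take $\theta$ as in the claim and label $E$ as follows.
Subsets of $B \cup H$ and subsets of $A_0 \cup A_1$ keep their labels.
On $B \cup A_0$ use a $\theta$-labelling which makes $\varphi(\bar{b}, \bar{a}_0)$ true.
On $B \cup A_1$ use the image under $h$ of a $\theta$-labelling which makes $\varphi(\bar{b}, \bar{a}_0)$ false.
These prescriptions agree where they overlap. Give all remaining sets labels which are accurate for $\mu_\theta$.
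Every local set is included in $B$, $A_0$ or $A_1$, where neither the law nor the labels have changed, and all other labels are accurate for $\mu_\theta$.
By Lemma~\ref{replacement} the resulting structure belongs to $\mbK$.
By Theorem~\ref{model completion} it embeds into $\mcM$ over $A_0 \cup A_1$.
The image of $\bar{b}$ satisfies $\varphi(\bar{x}, \bar{a}_0) \wedge \neg \varphi(\bar{x}, \bar{a}_1)$, which contradicts~(\ref{increasing chain}).
\hfill $\square$

\bigskip

\noindent
{\bf Proof of Theorem~\ref{no TP2}.}
Suppose that $T$ has $\TPtwo$. Take $\varphi$ and $(\bar{a}_{i,j} : i < \omega_1, j < \omega)$ as in Fact~\ref{indiscernible witnesses}~(ii),
and let $\bar{b}$ satisfy $\varphi(\bar{x}, \bar{a}_{i,0})$ for all $i$.
Let $B = \langle \bar{b} \rangle$, let $A_{i,j} = \langle \bar{a}_{i,j} \rangle$ and let $H_i$ be the kernel of row $i$.

If $t(\bar{a}_{i,j}) \in A_{i',j'}$ where $i' \neq i$, then $t(\bar{a}_{i,j}) \in H_i$, because row $i$ is indiscernible over row $i'$.
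So the sets $\bigcup_j A_{i,j} \setminus H_i$, for $i < \omega_1$, are pairwise disjoint.
As $B$ is countable we may, after removing countably many rows, assume that $B \cap A_{i,j} \subseteq H_i$ for all $i$ and $j$.
Then there is a bijection
\[
h_{i,j} : B \cup A_{i,0} \to B \cup A_{i,j}
\]
which is the identity on $B \cup H_i$ and sends $t(\bar{a}_{i,0})$ to $t(\bar{a}_{i,j})$ for every term $t$.
It commutes with the functions and restricts to an isomorphism on $A_{i,0}$.

\medskip

\noindent
{\bf Claim.} There is $i$ such that $h_{i,j}$ preserves $\mu$ for every $j$.

\medskip

\noindent
{\bf Proof of the claim.}
Otherwise there are, for every $i$, an index $j(i)$, tuples of terms $\bar{u}$ and $\bar{t}$, a quantifier free formula $\pi$ in the vocabulary $\{<\}$
and rationals $r < r'$ such that one of the numbers
\[
\mu\big(\pi(\bar{u}(\bar{b}), \bar{t}(\bar{a}_{i,0}))\big) \quad \text{ and } \quad
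\mu\big(\pi(\bar{u}(\bar{b}), \bar{t}(\bar{a}_{i,j(i)}))\big)
\]
is at most $r$ and the other is at least $r'$.
There are only countably many choices of $(\bar{u}, \bar{t}, \pi, r, r')$, so one choice works for infinitely many rows.
Let $m$ be as in Lemma~\ref{no shattering}, take $m$ such rows $i_1, \ldots, i_m$ and put $\bar{c}_l = \bar{t}(\bar{a}_{i_l, 0})$.
Given $\sigma \in \{-1, 1\}^m$, let $j_l \in \{0, j(i_l)\}$ be the index which gives the larger number if $\sigma_l = 1$ and the smaller number if
$\sigma_l = -1$.
Since every row is indiscernible over the others, some automorphism of $\mcM$ sends $\bar{a}_{i_l, j_l}$ to $\bar{a}_{i_l, 0}$ for all $l$.
Let $\bar{d}_\sigma$ be the image of $\bar{u}(\bar{b})$ under it.
Automorphisms preserve $\mu$, so the tuples $\bar{c}_l$ and $\bar{d}_\sigma$ contradict Lemma~\ref{no shattering}.
\hfill $\square$

\medskip

\noindent
Fix $i$ as in the claim and let $E = B \cup \bigcup_j A_{i,j}$.
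For every $j$ and every mixed $X \subseteq B \cup A_{i,0}$, replace the labels of $h_{i,j}(X)$ by the images under $h_{i,j}$ of the labels of $X$.
Keep all other labels.
The sets $h_{i,j}(X)$ are exactly the mixed subsets of $B \cup A_{i,j}$. So no set gets two prescriptions and no local set is affected.
The labels of $X$ are accurate for $\mu$, and therefore, by the claim, so are the new labels of $h_{i,j}(X)$.
By Lemma~\ref{replacement} the resulting structure belongs to $\mbK$.

In this structure $B \cup A_{i,0}$ and $\bigcup_j A_{i,j}$ are unchanged and every $h_{i,j}$ is an isomorphism.
Hence $\varphi(\bar{b}, \bar{a}_{i,j})$ holds in it for all $j$.
By Theorem~\ref{model completion} it embeds into $\mcM$ over $\bigcup_j A_{i,j}$.
Thus $\{\varphi(\bar{x}, \bar{a}_{i,j}) : j < \omega\}$ is consistent, which is a contradiction.
\hfill $\square$
\\

\noindent
This completes the proof of Theorem~\ref{main theorem}.

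\begin{rem}
By~(\ref{labels converge}) the relation $\mu(x < y) = 1$ is type-definable. It is a strict partial order with infinite chains,
although by Theorem~\ref{no strict order} no {\em definable} partial order has an infinite chain.
Since $T$ has $\SOP_n$ for all $n$, our construction does not decide the weaker conjecture, also discussed in \cite{FM},
that an $\NTPtwo$ theory which fails $\SOP_n$ for some $n$ is simple.
Moreover, $T$ has $2^{\aleph_0}$ types of pairs, so we have not settled the question of the introduction for $\omega$-categorical theories.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BY} I. Ben Yaacov, Continuous and random Vapnik--Chervonenkis classes,
{\em Israel Journal of Mathematics}, Vol. 173 (2009) 309--333.

\bibitem{CW} E. Casanovas, F. O. Wagner, The free roots of the complete graph,
{\em Proceedings of the American Mathematical Society}, Vol. 132 (2004) 1543--1548.

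\bibitem{CP} Z. Chatzidakis, A. Pillay, Generic structures and simple theories,
{\em Annals of Pure and Applied Logic}, Vol. 95 (1998) 71--92.

\bibitem{Che14} A. Chernikov, Theories without the tree property of the second kind,
{\em Annals of Pure and Applied Logic}, Vol. 165 (2014) 695--723.

\bibitem{Che26} A. Chernikov, $\SOP_2 = \SOP_3$, arXiv:2608.13291 (2026).

\bibitem{CT} G. Conant, C. Terry, Model theoretic properties of the Urysohn sphere,
{\em Annals of Pure and Applied Logic}, Vol. 167 (2016) 49--72.

\bibitem{Eva} D. M. Evans, Ample dividing, {\em The Journal of Symbolic Logic}, Vol. 68 (2003) 1385--1402.

\bibitem{FM} J. Freitag, S. Mutchnik, A counterexample to the stable forking conjecture, arXiv:2609.00436 (2026).

\bibitem{Kei} H. J. Keisler, Randomizing a model, {\em Advances in Mathematics}, Vol. 143 (1999) 124--158.

\bibitem{Kop19} V. Koponen, Supersimple $\omega$-categorical theories and pregeometries,
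{\em Annals of Pure and Applied Logic}, Vol. 170 (2019) 102718.

\bibitem{Mut26} S. Mutchnik, Reducing stable forking dependence to finitely many pregeometries, arXiv:2607.09069 (2026).

\bibitem{She90} S. Shelah, {\em Classification Theory and the Number of Non-isomorphic Models}, second edition, North-Holland (1990).

\bibitem{She96} S. Shelah, Toward classifying unstable theories,
{\em Annals of Pure and Applied Logic}, Vol. 80 (1996) 229--255.

\bibitem{TZ} K. Tent, M. Ziegler, {\em A Course in Model Theory}, Lecture Notes in Logic 40, Cambridge University Press (2012).

\end{thebibliography}

\end{document}
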